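\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\ul}{u^{\mathrm L}}
\newcommand{\ur}{u^{\mathrm R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\TV}{Tot.Var.}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Structure of BV solutions to general hyperbolic systems]{Global structure of admissible BV solutions to general strictly hyperbolic conservation laws in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the pointwise structure of small BV admissible solutions of a strictly hyperbolic system, with no assumption on the nonlinearity of its characteristic fields. The points of oscillation at least $\epsilon$ lie on $O(1/\epsilon)$ Lipschitz curves. Outside a countable set, the solution is either continuous or has a single admissible jump, with pointwise limits on the two sides of a cusp. At every point, without exception, it has a unique self-similar blow-up.

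For fields which are linearly degenerate or of finite type, the cusp is bounded by curves from one countable family. This contains the structure theorem of Bianchini and Yu for piecewise genuinely nonlinear systems. We show by an example that in general no such family exists.
\end{abstract}

\maketitle

\section{Introduction}

We study the local behaviour of solutions to the $N\times N$ system
\begin{equation}\label{e:cl}
u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0,
\end{equation}
where $f:\Omega\subset\R^N\to\R^N$ is smooth. The only structural hypothesis is strict hyperbolicity: $Df(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_N(u)$. We denote by $r_i(u)$, $l_i(u)$ dual bases of right and left eigenvectors. A state $u^*\in\Omega$ is fixed, and the data satisfy
\[
|u_0(-\infty)-u^*|+V_0\le\delta_0,\qquad V_0:=\TV\{u_0\},
\]
with $\delta_0>0$ small, depending on $f$ and $u^*$.

The integral curves of $r_i$ are the $i$-rarefaction curves. The $i$-th field is \emph{linearly degenerate} if $r_i\cdot\nabla\lambda_i\equiv0$. We say that it is of \emph{finite type} if for every $z\in\Omega$ there is $k\ge1$ with $(r_i\cdot\nabla)^k\lambda_i(z)\neq0$. Genuinely nonlinear fields have $k=1$, and the piecewise genuinely nonlinear fields of \cite{BY1} have $k\le2$.

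Let $s\mapsto S_i[\ul](s)$ be the $i$-th Hugoniot curve through $\ul$, with shock speed $\hat\sigma_i(s)$. The discontinuity $[\ul,\ur]$, with $\ur=S_i[\ul](s_0)$ and speed $\sigma=\hat\sigma_i(s_0)$, is \emph{Liu admissible} if $\hat\sigma_i(s)\ge\sigma$ for all $s$ between $0$ and $s_0$. Its \emph{contact set} $K[\ul,\ur]$ consists of the states $z$ on the closed Hugoniot arc from $\ul$ to $\ur$ such that
\[
f(z)-f(\ul)=\sigma(z-\ul).
\]
We order this compact set along the arc, and write $\prec$ for the order. The jump is \emph{simple} if $K=\{\ul,\ur\}$. For a general flux, $K$ may contain arcs or Cantor sets.

By an \emph{admissible solution} we mean a trajectory $u(t)=S_tu_0$ of the vanishing viscosity semigroup of Bianchini and Bressan \cite{BB}, with $u(t,\cdot)$ taken right continuous. Its jumps are Liu admissible. Conversely, Bressan and De Lellis \cite{BD} proved that a weak solution with values in the domain of $S$ and with Liu admissible jumps is such a trajectory.

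An arbitrary BV function of two variables has approximate limits or approximate jumps outside a set of zero length. Admissible solutions are known to be much better when the fields are suitably nonlinear. The first results are due to DiPerna \cite{DiP} and Liu \cite{Liu}, who used the Glimm scheme. For genuinely nonlinear systems, Bressan and LeFloch \cite{BL} found a countable set of points and countably many Lipschitz curves such that, away from the points, $u$ is continuous off the curves and has one-sided limits on them. Linearly degenerate fields were added in \cite[Theorem 10.4]{Bre}. Bianchini and Yu \cite{BY1} treated piecewise genuinely nonlinear systems, where several curves may be tangent at a composite jump. Ancona, Caravenna and Marson \cite{ACM} extended this to balance laws whose fields are piecewise genuinely nonlinear or linearly degenerate.

For a general flux, a structure theorem was proved for scalar equations in \cite{BY2}. It gives a countable exceptional set and limits outside cones at the remaining jumps, and it rests on an analysis of level sets. For general systems, an example in \cite{BY1} shows that the jump set need not be a union of arcs. A Lagrangian representation of solutions of general systems is constructed in \cite{BM,Mo}.

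Here we remove the nonlinearity assumption altogether. Let $H=\,]0,\infty[\,\times\R$. For $P=(\tau,\xi)\in H$ put $\ul=u(\tau,\xi-)$ and $\ur=u(\tau,\xi+)$, and call $P$ a \emph{jump point} if $\ul\ne\ur$. Let $\Cl(P)$ be the \emph{cluster set} of $u$ at $P$, that is, the set of all limits of $u(Z_n)$ with $Z_n\to P$. Its diameter is the oscillation $\osc(u;P)$, and
\[
D_\epsilon:=\{P\in H:\osc(u;P)\ge\epsilon\}
\]
is closed in $H$. A \emph{curve} is always a graph $x=y(t)$ over an interval.

\begin{theorem}\label{t:main}
Let $u$ be an admissible solution of \eqref{e:cl}. There are a countable set $\Theta\subset H$ and a countable family $\T$ of Lipschitz curves with the following properties.
\begin{enumerate}
\item[(i)] For every $\epsilon>0$, the set $D_\epsilon$ is covered by at most $CV_0/\epsilon$ curves of $\T$, where $C$ depends only on $f$ and $u^*$.
\item[(ii)] If $P\notin\Theta$ and $\ul=\ur$, then $u$ is continuous at $P$.
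\item[(iii)] If $P=(\tau,\xi)\notin\Theta$ and $\ul\neq\ur$, then $[\ul,\ur]$ is a Liu admissible discontinuity, of some family $i$ and speed $\sigma$. Moreover:
\begin{enumerate}
\item[(a)] Some curve of $\T$ passes through $P$ with derivative $\sigma$. There are Lipschitz curves $y^-\le y^+$, with $y^\pm(\tau)=\xi$ and $\dot y^\pm(\tau)=\sigma$, such that
\begin{equation}\label{e:sides}
\lim_{\substack{(t,x)\to P\\ x<y^-(t)}}u(t,x)=\ul,\qquad
\lim_{\substack{(t,x)\to P\\ x>y^+(t)}}u(t,x)=\ur .
\end{equation}
\item[(b)] $\{\ul,\ur\}\subset\Cl(P)\subset K[\ul,\ur]$. If the $i$-th field is linearly degenerate, then $\Cl(P)=\{\ul,\ur\}$.
\item[(c)] Let $a\prec b$ be consecutive elements of $\Cl(P)$. There is a curve $y\in\T$, defined on an open interval and consisting of jump points, with $y(\tau)=\xi$ and $\dot y(\tau)=\sigma$, such that all cluster values at $P$ from $\{x<y(t)\}$ are $\preceq a$, and all those from $\{x>y(t)\}$ are $\succeq b$.
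\end{enumerate}
\end{enumerate}
\end{theorem}

The order $V_0/\epsilon$ in (i) is optimal, as a linear system with jumps of size $\epsilon$ shows. The first part of the next corollary contains \cite[Theorem 1.1]{BY1}, together with the corresponding statement for linearly degenerate fields. It imposes a condition only on the field which carries the jump.

\begin{corollary}\label{c:finite}
Let $u$, $\Theta$, $\T$ be as in Theorem \ref{t:main}.
\begin{enumerate}
\item Let $P\notin\Theta$ be a jump point of a field which is linearly degenerate or of finite type. Then $\Cl(P)=\{\ul=z_0\prec\dots\prec z_p=\ur\}$ is finite. There are curves $y_1,\dots,y_p\in\T$ through $P$, with $\dot y_j(\tau)=\sigma$ and $y_1\le\dots\le y_p$ near $\tau$, such that, with $y_0=-\infty$ and $y_{p+1}=+\infty$,
\[
\lim_{\substack{(t,x)\to P\\ y_j(t)<x<y_{j+1}(t)}}u(t,x)=z_j,\qquad j=0,\dots,p.
\]
If the jump is simple or the field is linearly degenerate, then $p=1$.
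\item Suppose that, for each $i$, either the $i$-th field is linearly degenerate or $\lambda_i$ is constant on no arc of an $i$-rarefaction curve. Then the discontinuity set of $u$ differs by a countable set from a countable union of Lipschitz curves defined on open intervals.
\end{enumerate}
\end{corollary}

The second theorem has no exceptional set, so it also describes the interaction points. For genuinely nonlinear systems, local self-similarity goes back to \cite{DiP,BL}.

\begin{theorem}\label{t:tangent}
Let $u$ be an admissible solution of \eqref{e:cl}. For every $P=(\tau,\xi)\in H$,
\begin{equation}\label{e:radial}
\int_{H\setminus\{P\}}\frac{d\,\big|(t-\tau)D_tu+(x-\xi)D_xu\big|}{(t-\tau)^2+(x-\xi)^2}\le CV_0 .
\end{equation}
As $r\to0+$, the functions $Z\mapsto u(P+rZ)$ converge in $L^1_{loc}(\R^2)$ to a weak solution $U_P$, homogeneous of degree zero. For $t\ge0$ it is the solution of the Riemann problem $(\ul,\ur)$. For all but countably many unit vectors $e$,
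\[
\lim_{r\to0+,\ e'\to e}u(P+re')=U_P(e).
\]
\end{theorem}

One would like to take the curves $y^\pm$ of \eqref{e:sides} from a fixed countable family, as in Corollary \ref{c:finite} and in the earlier theorems for systems. This is impossible in general.

\begin{theorem}\label{t:example}
There is a smooth, strictly hyperbolic $2\times2$ system which has admissible solutions of arbitrarily small total variation with the following property. For every countable set $\Theta$ and every countable family $\T$ of continuous curves, there is a jump point $P\notin\Theta$ such that the first limit in \eqref{e:sides} fails for every $y^-\in\T$ through $P$.
\end{theorem}

The proofs do not follow individual fronts. The quadratic interaction estimate of Bianchini and Modena \cite{BM} yields a measure on positions and speeds of waves, which solves a transport equation with a finite source. It is a weak Eulerian form of their Lagrangian representation. Two choices of test function give Theorem \ref{t:main}(i) and \eqref{e:radial}, the latter in analogy with the monotonicity formula for varifolds. The rest of Theorem \ref{t:main} is first proved forward in time, and then extended to full neighbourhoods of all but countably many points. This last step adapts the idea of Young's theorem on one-sided cluster sets \cite{Yo}. We do not treat source terms, nor the convergence of approximate shock curves, which is also studied in \cite{BL,BY1}.

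The paper is organized as follows. Section \ref{s:rp} recalls the semigroup and the Riemann solver. Section \ref{s:glimm} states the estimates that we use for the Glimm scheme, and constructs the wave measure. Section \ref{s:cover} constructs the curves covering $D_\epsilon$. Theorem \ref{t:tangent} is proved in Section \ref{s:tangent}, Theorem \ref{t:main} and its corollary in Section \ref{s:proof}, and Theorem \ref{t:example} in Section \ref{s:example}.

\section{The semigroup and the Riemann problem}\label{s:rp}

We write $A\lesssim A'$ if $A\le CA'$ with $C$ depending only on $f$ and $u^*$. All solutions below take values in a small closed ball $B$ centred at $u^*$. We take $\delta_0$ so small that the quoted results also apply to data obtained by truncating $u(t,\cdot)$. After a change of variable $x\mapsto(x+ct)/2c$, which does not affect the statements, we may assume that the speed of propagation is at most $1$ and that
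\[
0<\check\lambda_0<\lambda_1(z)<\check\lambda_1<\dots<\lambda_N(z)<\check\lambda_N<1,\qquad z\in B.
\]

We use the following facts from \cite[Theorem 1 and Section 13]{BB}. The semigroup commutes with translations and with the dilations of $(t,x)$, it preserves the limits at $x=\pm\infty$, and
\begin{gather}
\TV\{S_tv\}\lesssim\TV\{v\},\qquad \|S_tv-S_sv\|_{L^1}\lesssim\TV\{v\}\,|t-s|,\label{e:bv}\\
\int_{a+t}^{b-t}|S_tv-S_t\tilde v|\,dx\lesssim\int_a^b|v-\tilde v|\,dx,\qquad -\infty\le a<b\le\infty.\label{e:lip}
\end{gather}
Replacing $u(s,\cdot)$ by constants outside $]a,b[$ gives the tame oscillation estimate
\begin{equation}\label{e:tame}
\osc\big\{u;\ t>s,\ a+(t-s)<x<b-(t-s)\big\}\lesssim\TV\{u(s);\,]a,b[\}.
\end{equation}

The solution $\omega(x/t)$ of a Riemann problem consists of $N$ waves \cite[Section 14]{BB}. The $k$-th wave has a signed strength $s_k$, and $\sum|s_k|$ is comparable to the size of the initial jump. It is described by a Lipschitz curve of states, with tangent close to $r_k(u^*)$, and by a monotone speed function $\sigma_k$ with values in $]\check\lambda_{k-1},\check\lambda_k[$. Both are defined on the interval $I(s_k)$ between $0$ and $s_k$. The function $\sigma_k$ is constant if the field is linearly degenerate. Define the \emph{speed distribution}
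\[
\rho:=\sum_k(\sigma_k)_\#\big(\mathcal L^1|_{I(s_k)}\big).
\]
As measures in the variable $\sigma=x/t$,
\begin{equation}\label{e:fan}
|D\omega|\lesssim\rho,\qquad Df(\omega)=\sigma D\omega .
\end{equation}
Cutting the fan at a given speed produces two Riemann solutions, whose waves are the corresponding portions of the original ones, with the same speeds.

Finally, let $[\ul,\ur]$ be an $i$-discontinuity of speed $\sigma$. We associate with it
\[
g(z):=f(z)-\sigma z,\qquad \ell:=\pm l_i(u^*),
\]
with the sign chosen so that $\ell\cdot\ul<\ell\cdot\ur$. If $z\ne z'$ in $B$ satisfy $g(z)=g(z')$, then $z-z'$ is an $i$-th eigenvector of an average of $Df$ over a segment in $B$. Hence the two states lie on each other's $i$-Hugoniot curves, and
\begin{equation}\label{e:inj}
|z-z'|\lesssim|\ell\cdot(z-z')|.
\end{equation}
Therefore
\begin{equation}\label{e:K}
K[\ul,\ur]=\big\{z\in B:\ g(z)=g(\ul),\ \ell\cdot\ul\le\ell\cdot z\le\ell\cdot\ur\big\},
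\end{equation}
and on this set $z\prec z'$ means $\ell\cdot z<\ell\cdot z'$.

\section{Glimm approximations and the wave measure}\label{s:glimm}

\subsection{The scheme and the known estimates}
Fix a sequence $\vartheta_n\in[0,1]$ such that any $n$ consecutive terms have discrepancy $O((1+\log n)/n)$, for instance the van der Corput sequence. For a mesh $h>0$ put $t_n=nh$ and $x_m=mh$. The Glimm approximation $u^h$ is an exact solution in each strip $t_n\le t<t_{n+1}$. On $[x_m,x_{m+1}[$ it restarts from the constant $u^h(t_n-,x_m+\vartheta_nh)$, where $u^h(0-,\cdot)=u_0$. Let $s_k^{n,m}$, $\sigma_k^{n,m}$, $\rho^{n,m}$ refer to the Riemann problem at $(t_n,x_m)$. The total strength of the waves is $\lesssim V_0$ at all times.

For $n\ge1$, the Riemann problem at $(t_n,x_m)$ arises by merging two others. The first consists of the waves from $(t_{n-1},x_{m-1})$ with speed $>\vartheta_n$. The second consists of the waves from $(t_{n-1},x_m)$ with speed $\le\vartheta_n$. Call their strengths $s_k'$ and $s_k''$, write $s_k=s_k^{n,m}$, and put
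\[
e^{n,m}:=\sum_k|s_k-s_k'-s_k''|,\qquad c^{n,m}:=\sum_k\big(|s_k'|+|s_k''|-|s_k'+s_k''|\big).
\]
The incoming $k$-waves which are not cancelled define a speed function on $I(s_k'+s_k'')$. Let $\Delta\sigma_k^{n,m}$ be its $L^1$ distance from $\sigma_k^{n,m}$ on $I(s_k'+s_k'')\cap I(s_k)$. The following three results hold for every strictly hyperbolic system and for data of small total variation.

\smallskip
\noindent\textbf{(G1)} (\cite{MB}; see also \cite{AM,BM}.) For every $t\ge0$, $u^h(t)\to S_tu_0$ in $L^1_{loc}$ as $h\to0$.

\smallskip
\noindent\textbf{(G2)} (Bianchini \cite{Bi}.) One has $\sum_{n,m}e^{n,m}\lesssim Q_0$, where
\[
Q_0:=\sum_{k\ne k'}\sum_{m,m'}|s_k^{0,m}||s_{k'}^{0,m'}|+\sum_k\sum_{m,m'}\iint\big|\sigma_k^{0,m}(a)-\sigma_k^{0,m'}(b)\big|\,da\,db .
\]
This combines the two main estimates of \cite{Bi}: $e^{n,m}$ is bounded by the amount of interaction, and the amount of interaction by the decrease of the interaction potential. The initial value of that potential is $\lesssim Q_0$.

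\smallskip
\noindent\textbf{(G3)} (Bianchini and Modena \cite[Theorem 1.1 and Section 2]{BM}.) One has
\[
\sum_{n,m}a^{n,m}\lesssim V_0,\qquad\text{where } a^{n,m}:=e^{n,m}+c^{n,m}+\sum_k\Delta\sigma_k^{n,m}.
\]

Strengths depend on a normalization of the eigenvectors, but $u^h$ does not. Since (G2) and (G3) are used in separate proofs, each may be read with the normalization of its source.

\subsection{The wave measure}
For a function $\psi(t,x,\sigma)$ write
\[
[\psi](t,x):=\sup_{\sigma\in[0,1]}|\psi|+\sup_{\sigma\in[0,1]}|\psi_\sigma|.
\]

\begin{proposition}\label{p:kin}
There are a nonnegative measure $\nu=\nu_t(dx,d\sigma)\,dt$ on $H\times[\check\lambda_0,\check\lambda_N]$ and a nonnegative measure $\mu$ on $H$, with $\|\nu_t\|\lesssim V_0$ and $\mu(H)\lesssim V_0$, such that the following holds.
\begin{enumerate}
\item For continuous functions $\alpha,\beta$ on $H$ and Borel sets $E\subset H$,
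\begin{equation}\label{e:dom}
|\alpha D_tu+\beta D_xu|(E)\lesssim\int_{(t,x)\in E}|\beta-\alpha\sigma|\,d\nu .
\end{equation}
In particular $\TV\{u(t);\,]a,b[\}\lesssim\nu_t(]a,b[\,\times[0,1])$ for a.e.\ $t$ and all $a<b$.
\item If $\psi$ is smooth, is bounded together with its first derivatives, and vanishes for $t$ outside a compact subset of $]0,\infty[$, then
\begin{equation}\label{e:kin}
\Big|\int(\psi_t+\sigma\psi_x)\,d\nu\Big|\le\int[\psi]\,d\mu .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Define
\[
\hat\nu^h:=\sum_{n,m}h\,\delta_{(t_n,x_m)}\otimes\rho^{n,m}(d\sigma)\otimes\delta_{\vartheta_{n+1}}(d\vartheta),\qquad
\mu^h:=\sum_{n,m}a^{n,m}\delta_{(t_n,x_m)} .
\]
Along a subsequence these converge vaguely to measures $\hat\nu$ and $\mu$. Let $\nu$ be the $(t,x,\sigma)$-marginal of $\hat\nu$. The mass bounds follow from (G3) and the bound on the total strength.

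\textbf{Step 1.} Let $\psi$ be smooth, with compact support in $H\times[0,1]$, and put
\[
F_n:=\sum_m\int\psi(t_n,x_m,\sigma)\,d\rho^{n,m}.
\]
At a node, the outgoing and incoming waves are matched except for a set of measure at most $e^{n,m}+c^{n,m}$. The speeds of the matched waves differ by $\sum_k\Delta\sigma_k^{n,m}$ in $L^1$. Therefore
\begin{equation}\label{e:step}
F_{n+1}-F_n=h\sum_m\int\big(\psi_t+\one_{\{\sigma>\vartheta_{n+1}\}}\psi_x\big)(t_n,x_m,\sigma)\,d\rho^{n,m}+O(h^2)+E_n,
\end{equation}
where $|E_n|\le\sum_ma^{n+1,m}[\psi](t_{n+1},x_m)$. Only $O(1/h)$ indices $n$ contribute. In particular $\sum_n|F_{n+1}-F_n|$ is bounded uniformly in $h$.

\textbf{Step 2.} Let $\phi\in C([0,1])$ have mean zero. By equidistribution,
\[
\max_{n\le T/h}\ h\Big|\sum_{j\le n}\phi(\vartheta_j)\Big|\to0\qquad\text{for every }T.
\]
Summation by parts and Step 1 give $\int\psi\phi\,d\hat\nu^h=\sum_nh\phi(\vartheta_{n+1})F_n\to0$. Thus $\hat\nu=\nu\otimes d\vartheta$, and the set $\{\sigma=\vartheta\}$ is $\hat\nu$-negligible. We may therefore sum \eqref{e:step} over $n$ and pass to the limit. Since $\int_0^1\one_{\{\sigma>\vartheta\}}\,d\vartheta=\sigma$, we obtain \eqref{e:kin}. A cutoff in $x$ extends it to the stated class of test functions.

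\textbf{Step 3.} For $\varphi\in C_c(H;\R^N)$, \eqref{e:fan} and uniform continuity give
\[
\Big|\int\varphi\cdot\big(\beta\,dD_xu^h-\alpha\,dD_xf(u^h)\big)\Big|\lesssim\int|\varphi|\,|\beta-\alpha\sigma|\,d\hat\nu^h+o(1).
\]
By (G1), $D_xu^h$ and $D_xf(u^h)$ converge vaguely to $D_xu$ and $D_xf(u)=-D_tu$. This proves \eqref{e:dom}.
\end{proof}

\section{Construction of the covering curves}\label{s:cover}

We order $H$ partially, by declaring that $(\tau,\xi)$ precedes $(\tau',\xi')$ if $|\xi'-\xi|\le\tau'-\tau$.

\begin{lemma}\label{l:cover}
The set $D_\epsilon$ is the union of at most $CV_0/\epsilon$ chains.
\end{lemma}

\begin{proof}
By Dilworth's theorem \cite{Dil}, which holds for infinite partially ordered sets of finite width, it is enough to bound the number of pairwise incomparable points. Let $P_j=(\tau_j,\xi_j)\in D_\epsilon$, $j=1,\dots,n$, be such points, and put $\tau_0=\min\tau_j$.

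We have $|\tau_j-\tau_k|<|\xi_j-\xi_k|$ for $j\ne k$. Hence for small $d>0$ the intervals $I_j=\,]\xi_j-d,\xi_j+d[$ are disjoint, and there is a bounded smooth function $\theta\ge\tau_0$ with $|\theta'|\le1$ and $\theta=\tau_j$ on $I_j$. Let $0<\delta<\min\{d,\tau_0/2\}$. Choose smooth nondecreasing functions $X$ and $\chi$ such that $X=0$ on $]-\infty,0]$ and $X=1$ on $[\delta,\infty[$, while $\chi=0$ near $0$ and $\chi=1$ on $[\tau_0/2,\infty[$. For $\psi=\chi(t)X(\theta(x)-t)$,
\[
\psi_t+\sigma\psi_x=\chi'(t)-(1-\sigma\theta'(x))\,X'(\theta(x)-t).
\]
Since $1-\sigma\theta'\ge1-\check\lambda_N>0$, \eqref{e:kin} yields
\[
\sum_{j=1}^n\int X'(\tau_j-t)\,\nu_t(I_j\times[0,1])\,dt\le\int X'(\theta(x)-t)\,d\nu\lesssim V_0 .
\]
For $\tau_j-\delta<t<\tau_j$, the triangle in \eqref{e:tame} with base $\{t\}\times I_j$ is a neighbourhood of $P_j$. Thus
\[
\epsilon\lesssim\TV\{u(t);I_j\}\lesssim\nu_t(I_j\times[0,1])
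\]
for a.e.\ such $t$, and we conclude that $n\epsilon\lesssim V_0$.
\end{proof}

Apply the lemma with $\epsilon=2^{-k}$, $k\in\mathbb Z$, and replace each chain by its closure in $H$, which is again a chain in $D_\epsilon$. It is the graph of a $1$-Lipschitz function on a relatively closed set $F\subset\,]0,\infty[$. Extend this function affinely across the complementary intervals with both endpoints in $F$, and by constants on the others. Let $\T_0$ be the countable family of curves so obtained. It satisfies Theorem \ref{t:main}(i). In particular,
\begin{equation}\label{e:lines}
\text{each line $\{t=\tau\}$ contains at most countably many discontinuity points of $u$.}
\end{equation}
Let $\Theta_0$ consist of those points of the chains whose time coordinate is not a two-sided accumulation point of the corresponding set $F$. It is countable.

\section{Proof of Theorem \ref{t:tangent}}\label{s:tangent}

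\begin{proof}[Proof of Theorem \ref{t:tangent}]
Write $s=t-\tau$ and, for $s\ne0$, $\zeta=(x-\xi)/s$. Then
\[
(\partial_t+\sigma\partial_x)\zeta=(\sigma-\zeta)/s.
\]

\textbf{Step 1.} Let $G_\delta(z)=\arctan\sqrt{z^2+\delta^2}$. Then $|G_\delta|\le\pi/2$, $|G_\delta'|\le1$, and
\[
0\le zG_\delta'(z)\to\frac{|z|}{1+z^2}\qquad\text{as }\delta\to0.
\]
Take $\psi=\theta(t)G_\delta(\zeta-\sigma)$ in \eqref{e:kin}, where $\theta$ is a cutoff function supported in $]0,\tau[$ or in $]\tau,\infty[$, with $0\le\theta\le1$ and $\int|\theta'|\le2$. As $s$ has constant sign on the support of $\theta$,
\[
\int\theta(t)\,\frac{(\zeta-\sigma)G_\delta'(\zeta-\sigma)}{|s|}\,d\nu\lesssim V_0 .
\]
Letting $\delta\to0$ and $\theta\to1$, we obtain from Fatou's lemma
\begin{equation}\label{e:dini}
\int_{t\ne\tau}\frac{|\zeta-\sigma|}{|s|(1+\zeta^2)}\,d\nu\lesssim V_0 .
\end{equation}
The line $\{t=\tau\}$ is $\nu$-negligible. So \eqref{e:dom} with $\alpha=t-\tau$ and $\beta=x-\xi$ turns \eqref{e:dini} into \eqref{e:radial}.

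\textbf{Step 2.} Put $W_t(\zeta)=u(t,\xi+s\zeta)$. In these coordinates $\partial_tW$ corresponds to $D_tu+\zeta D_xu$, and $d\zeta\,dt=dx\,dt/|s|$. By \eqref{e:dom} and \eqref{e:dini}, for every $R$ the continuous path $t\mapsto W_t\in L^1(-R,R)$ has finite length on each side of $\tau$. Hence $W_t\to W^\pm$ in $L^1_{loc}$ as $t\to\tau\pm$, and the rescalings converge to
\[
U_P(t,x):=W^\pm(x/t),\qquad \pm t>0.
\]
The rescalings are weak solutions and, by \eqref{e:bv}, they are uniformly Lipschitz in time with values in $L^1_{loc}$. The same is therefore true of $U_P$. At $t=0$ they converge to the Riemann data $(\ul,\ur)$. By \eqref{e:lip}, $U_P$ is the Riemann solution for $t\ge0$.

\textbf{Step 3.} For $\chi\in C_c^\infty(\R)$ put $M_\chi(t)=\int\chi(\zeta)\,d\nu_t$. Take $\psi=\theta(t)\chi(\zeta)$ in \eqref{e:kin}, where $\theta$ is any test function supported away from $\tau$. By \eqref{e:dini},
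\[
\Big|\int\theta'M_\chi\,dt\Big|\le C_\chi\sup|\theta|.
\]
So $M_\chi$ has essential one-sided limits at $\tau$. Using a countable dense set of functions $\chi$, we see that $\zeta_\#\nu_t$ converges vaguely to finite measures $m^\pm$ as $t\to\tau\pm$ outside a null set of times. By Proposition \ref{p:kin}(1),
\[
\limsup_{t\to\tau\pm}\TV\{W_t;\,]\zeta_0-\delta,\zeta_0+\delta[\}\lesssim m^\pm([\zeta_0-\delta,\zeta_0+\delta]).
\]
Here no times need be excluded, because the total variation is lower semicontinuous in $L^1$.

If $\zeta_0$ is not an atom of $m^\pm$, the right-hand side tends to zero with $\delta$. Together with the $L^1$ convergence, this shows that $W^\pm$ is continuous at $\zeta_0$ and that $W_t(\zeta)\to W^\pm(\zeta_0)$ as $(t,\zeta)\to(\tau\pm,\zeta_0)$. The excluded directions are the two horizontal ones and those given by the atoms.
\end{proof}

The next lemma is a standard dimension reduction argument; compare \cite{Wh} and Step 1 of the proof in \cite{BD}.

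\begin{lemma}\label{l:single}
There is a countable set $\Theta_1$ such that, at every jump point $P\notin\Theta_1$, the Riemann problem $(\ul,\ur)$ is solved by a single Liu admissible discontinuity.
\end{lemma}

\begin{proof}
Extend $u$ by $u_0$ for $t<0$. Put $u_{P,r}(Z)=u(P+rZ)$, and use the norm $\|w\|=\int_{\R^2}|w|\exp(-|Z|)\,dZ$. A translation by a unit vector increases this norm by a factor at most $3$. Let
\[
d(P):=\min_{|e|=1}\|U_P(\cdot+e)-U_P\|,\qquad\Theta_1:=\{P:d(P)>0\}.
\]
For $j,k\in\N$ and $W$ in a countable dense set of functions, let $E$ be the set of points $P$ with $d(P)>8/k$ and $\|u_{P,r}-W\|\le1/k$ for all $r<1/j$. These countably many sets cover $\Theta_1$. Suppose that $P,P'\in E$ and $P'=P+re$, with $|e|=1$ and $0<r<1/j$. Then $u_{P',r}=u_{P,r}(\cdot+e)$, so
\[
\|U_P(\cdot+e)-U_P\|\le3\|U_P-u_{P,r}\|+\|u_{P',r}-U_P\|\le8/k,
\]
a contradiction. Each $E$ is thus discrete, and $\Theta_1$ is countable.

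If $d(P)=0$, then by homogeneity $U_P$ is invariant under all translations along some line $\R e$, and it is constant on each side of this line. At a jump point $U_P(0,\cdot)$ is not constant, so the line is not horizontal. The Riemann solution is therefore a single jump, which is Liu admissible by \cite{BB}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Suppose that the Riemann problem $(\ul,\ur)$ is solved by a single $i$-discontinuity of speed $\sigma$, and let $g$ and $\ell$ be as in Section \ref{s:rp}. We say that a function $v$ is \emph{$\eta$-close to $[\ul,\ur]$} on a rectangle if the following conditions hold there.
\begin{enumerate}
\item[(C1)] $|g(v)-g(\ul)|\le\eta$.
\item[(C2)] $\ell\cdot\ul-\eta\le\ell\cdot v\le\ell\cdot\ur+\eta$, and $\ell\cdot v(t,x)\le\ell\cdot v(t,x')+\eta$ whenever $x<x'$.
\item[(C3)] If the $i$-th field is linearly degenerate, then $\dist(v,\{\ul,\ur\})\le\eta$.
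\end{enumerate}
All rectangles are open and have sides parallel to the axes.

\begin{lemma}\label{l:forward}
Let $v_0(0-)=\ul$, $v_0(0+)=\ur$ and $\TV\{v_0;\R\setminus\{0\}\}\le\eta$, with $\eta$ small. Then $v(t)=S_tv_0$ is $C\eta$-close to $[\ul,\ur]$ on $H$.
\end{lemma}

\begin{proof}
The conditions pass to $L^1_{loc}$ limits at each time. By \eqref{e:lip} we may thus assume that $v_0$ is constant on $]-\delta,0[$ and on $]0,\delta[$, for some $\delta>0$.

\textbf{Step 1.} Let $v_0^-$ equal $v_0$ for $x<0$ and $\ul$ for $x>0$. Let $v_0^+$ equal $\ur$ for $x<0$ and $v_0$ for $x>0$. Both have total variation at most $\eta$. For $h<\delta/2$, finite propagation speed shows that $v(h)=S_hv_0^-$ for $x<\sigma h$ and $v(h)=S_hv_0^+$ for $x>\sigma h$. By \eqref{e:bv},
\[
\|v(h,\cdot+\sigma h)-v_0\|_{L^1}\lesssim\eta h.
\]
Translation invariance and \eqref{e:lip} then give, for all $t$,
\[
\|v(t+h,\cdot+\sigma h)-v(t)\|_{L^1}\lesssim\eta h .
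\]
Test with $\varphi\in C_c^1(\R)$, divide by $h$ and let $h\to0$. By the equation,
\[
\Big|\int\varphi'\,g(v(t))\,dx\Big|\lesssim\eta\sup|\varphi|,
\]
that is, $\TV\{g(v(t))\}\lesssim\eta$. Since $|v(t,-\infty)-\ul|\le\eta$, (C1) follows.

\textbf{Step 2.} Consider the Glimm approximations $v^h$ with $h<\delta/2$. One initial node carries the jump $[\ul,\ur]$. It is a single $i$-wave with constant speed function, which we call the main wave. The other initial waves have total strength $\lesssim\eta$. The main wave paired with itself contributes nothing to $Q_0$, so (G2) gives
\begin{equation}\label{e:small}
\sum_{n,m}e^{n,m}\lesssim Q_0\lesssim\eta .
\end{equation}
Let $B_n$ be the total strength at time $t_n$ of all waves other than the $i$-waves having the sign of the main wave. Splitting a fan does not change this quantity, and adding strengths does not increase it. Hence $B_n\le B_{n-1}+\sum_me^{n,m}$, and $B_n\lesssim\eta$ for all $n$.

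Across an $i$-wave with the sign of the main wave, $\ell\cdot v^h$ increases. The negative variation of $\ell\cdot v^h(t)$ is therefore $\lesssim\eta$. The limits of $v^h(t)$ at $\mp\infty$ are within $\eta$ of $\ul$ and $\ur$, respectively. Now (C2) follows from (G1).

\textbf{Step 3.} If the $i$-th field is linearly degenerate, sampling never splits an $i$-wave. We follow the main wave, letting it absorb the $i$-waves that it meets. At time $t_n$, the total strength of all the other waves increases by at most $\sum_me^{n,m}$. By \eqref{e:small} it stays $\lesssim\eta$. Hence $v^h$ is within $C\eta$ of $\ul$ to the left of the main wave, and within $C\eta$ of $\ur$ to its right. This gives (C3).
\end{proof}

We now pass from forward neighbourhoods to full ones.

\begin{lemma}\label{l:young}
There is a countable set $\Theta_2$ such that the following holds at every $P\notin\Theta_1\cup\Theta_2$. If $\ul=\ur$, then $u$ is continuous at $P$. If $\ul\ne\ur$, then for every $\eta>0$ the solution $u$ is $\eta$-close to $[\ul,\ur]$ on some rectangle containing $P$.
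\end{lemma}

\begin{proof}
Write $R(P,r)=\,]\tau,\tau+r[\,\times\,]\xi-r,\xi+r[$. Given $E\subset H$, call $P\in E$ \emph{$r$-initial} if it lies in no $R(P',r)$ with $P'\in E$. Two $r$-initial points in the same open square of side $r$ have the same time coordinate, since otherwise the later one would not be $r$-initial. So the $r$-initial points lie on countably many horizontal lines. By \eqref{e:lines}, only countably many of them are discontinuity points of $u$. We apply this to two countable families of sets $E$, and let $\Theta_2$ collect all the initial points at which $u$ is discontinuous.

\textbf{Case 1.} For $j,k\in\N$, let $E$ be the set of points $P$ such that the oscillation of $u$ on $R(P,1/j)$ is at most $1/k$. Take $r=1/j$. If $\ul=\ur$ at $P$, then by \eqref{e:tame}, for every $k$, the point $P$ belongs to such a set $E$. If $P$ is not initial in $E$, it lies in an open rectangle $R(P',1/j)$ with $P'\in E$, and hence $\osc(u;P)\le1/k$. This proves the first assertion.

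\textbf{Case 2.} For each $k$, partition the space of triples $(\ul,\ur,\sigma)$ into cubes of side $1/k$. Fix $j$, $k$, one such cube, the family $i$ and the sign of $\ell$. Let $E$ consist of the jump points $P\notin\Theta_1$ with these parameters such that $u$ is $1/k$-close to the jump at $P$ on $R(P,1/j)$. Again take $r=1/j$.

For every $k$, each jump point $P\notin\Theta_1$ belongs to one of these sets. Indeed, replace $u(\tau,\cdot)$ by constants outside $]\xi-2/j,\xi+2/j[$. This does not change $u$ on $R(P,1/j)$, and the variation of the new data away from $\xi$ tends to zero as $j\to\infty$. So Lemma \ref{l:forward} applies.

If $P\notin\Theta_2$, then $P\in R(P',1/j)$ for some $P'\in E$. The triples at $P$ and $P'$ differ by $O(1/k)$. On this rectangle $u$ is therefore $C/k$-close to the jump at $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\Theta=\Theta_0\cup\Theta_1\cup\Theta_2$. We define a second family of curves $\T_1$. Take a covector $\ell=\pm l_i(u^*)$, a rational number $c$, and a rectangle $I\times I'\subset H$ with rational vertices. Suppose that there are $d>0$ and a Lipschitz function $y:I\to I'$ such that, in the rectangle,
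\begin{equation}\label{e:gap}
\ell\cdot u<c-d\quad\text{for }x<y(t),\qquad \ell\cdot u>c+d\quad\text{for }x\ge y(t).
\end{equation}
Then $y$ is uniquely determined, and we put it in $\T_1$. This family is countable, and its curves consist of jump points. Set $\T=\T_0\cup\T_1$.

Part (i) was proved in Section \ref{s:cover}, and (ii) is contained in Lemma \ref{l:young}. Let $P\notin\Theta$ be a jump point. By Lemma \ref{l:single} it carries a Liu admissible discontinuity. Write $w=\ell\cdot u$ and $s=t-\tau$.

\textbf{Step 1.} By Lemma \ref{l:young}, every $z\in\Cl(P)$ satisfies $g(z)=g(\ul)$ and $\ell\cdot\ul\le\ell\cdot z\le\ell\cdot\ur$. In the linearly degenerate case it also satisfies $z\in\{\ul,\ur\}$. With \eqref{e:K}, this proves (b).

\textbf{Step 2.} We claim that, for every $\kappa>0$,
\begin{equation}\label{e:cone}
\lim_{\substack{(t,x)\to P\\ x<\xi+\sigma s-\kappa|s|}}u=\ul,\qquad
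\lim_{\substack{(t,x)\to P\\ x>\xi+\sigma s+\kappa|s|}}u=\ur .
\end{equation}
Fix $\eta>0$ and a rectangle given by Lemma \ref{l:young}. Let $(t,x)$ be close to $P$, with $d:=\xi+\sigma s-x>\kappa|s|$. The parallelogram with horizontal sides $\{\tau\}\times[\xi-d,\xi]$ and $\{t\}\times[x,x+d]$ lies in the rectangle. The flux through its other two sides is $g(u)$, so conservation and (C1) give
\[
\Big|\int_x^{x+d}u(t,x')\,dx'-\int_{\xi-d}^{\xi}u(\tau,x')\,dx'\Big|\le2\eta|s| .
\]
Using (C2) twice,
\[
w(t,x)\le\eta+\frac1d\int_x^{x+d}w(t,x')\,dx'\le\ell\cdot\ul+2\eta+\frac{C\eta}{\kappa}.
\]
As $\eta$ is arbitrary, every cluster value $z$ from the first region satisfies $\ell\cdot z\le\ell\cdot\ul$. By Step 1, $z=\ul$. The second limit is symmetric.

The regions in \eqref{e:cone} are open. Hence, for each $\epsilon>0$,
\begin{equation}\label{e:tang}
x-\xi-\sigma s=o(|s|)\qquad\text{as }(t,x)\to P\text{ within }D_\epsilon .
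\end{equation}

\textbf{Step 3.} The point $P$ belongs to one of the chains of Section \ref{s:cover}. Since $P\notin\Theta_0$, the time $\tau$ is a two-sided accumulation point of the corresponding set $F$. By \eqref{e:tang}, the associated curve of $\T_0$ has derivative $\sigma$ at $\tau$ relative to $F$. The estimate $o(|s|)$ is preserved by affine interpolation between two times on the same side of $\tau$. So the curve is differentiable at $\tau$, with derivative $\sigma$.

Next choose $r_k\downarrow0$ such that, within distance $3r_k$ of $P$, the limits \eqref{e:cone} with $\kappa=1/k$ are attained up to an error $1/k$. Put $\kappa(r)=1/k$ for $r_{k+1}<r\le r_k$, and $\kappa(r)=1$ for $r>r_1$. Define
\[
y^\pm(t):=\xi+\sigma s\pm\int_0^{2|s|}\kappa(r)\,dr .
\]
These curves are Lipschitz, and $\dot y^\pm(\tau)=\sigma$. Let $(t,x)$ be near $P$, with $x<y^-(t)$. One possibility is $x<\xi+\sigma s-|s|$, and then \eqref{e:cone} applies with $\kappa=1$. Otherwise $s\ne0$ and $|(t,x)-P|\le3|s|$. Let $k$ satisfy $r_{k+1}<|s|\le r_k$. Then $x<\xi+\sigma s-|s|/k$, so $|u(t,x)-\ul|\le1/k$. The other side is treated in the same way, and (a) follows.

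\textbf{Step 4.} Let $a\prec b$ be consecutive in $\Cl(P)$. Choose $c\in\mathbb Q$ and $d>0$ with
\[
\ell\cdot a<c-d<c+d<\ell\cdot b.
\]
On a small rectangle around $P$, the function $w$ takes no value in $[c-d,c+d]$, and (C2) holds with $\eta=d$. So, as $x$ increases, $w(t,x)$ cannot pass from above $c$ to below $c$.

Inside this rectangle take a small rational one, $I\times I'\ni P$, with $|I|$ much smaller than $\dist(\xi,\partial I')$. By \eqref{e:cone}, $w<c$ near its left side and $w>c$ near its right side. Thus \eqref{e:gap} holds for a unique function $y:I\to I'$, and $y(\tau)=\xi$. By \eqref{e:bv},
\[
2d\,|y(t)-y(t')|\le\|w(t)-w(t')\|_{L^1}\lesssim|t-t'|,
\]
so $y\in\T_1$. Its graph lies in some $D_\epsilon$, and \eqref{e:tang} gives $\dot y(\tau)=\sigma$. The assertion on cluster values follows from \eqref{e:gap}, because $a$ and $b$ are consecutive. This proves (c).
\end{proof}

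\begin{proof}[Proof of Corollary \ref{c:finite}]
(1) In the linearly degenerate case, $\Cl(P)=\{\ul,\ur\}$. Let the field be of finite type, and suppose that $K[\ul,\ur]$ has an accumulation point $z$. Let $\gamma(s)=S_i[z](s)$, with speed $\hat\sigma(s)$. Then $\hat\sigma(s)=\sigma$ along a sequence $s\to0$, so $\hat\sigma-\sigma$ vanishes to infinite order at $0$. Differentiating the Rankine--Hugoniot relation gives
\[
(Df(\gamma)-\sigma)\gamma'=(\hat\sigma-\sigma)\gamma'+\hat\sigma'(\gamma-z).
\]
Multiplying by the left eigenvectors, we find that $\lambda_i(\gamma)-\sigma$ and $l_j(\gamma)\cdot\gamma'$, $j\ne i$, vanish to infinite order at $0$. So $\gamma$ has infinite order of contact with the rarefaction curve through $z$, and $(r_i\cdot\nabla)^k\lambda_i(z)=0$ for all $k\ge1$. This is a contradiction. Hence $K[\ul,\ur]$ is finite, and so is $\Cl(P)$.

Now apply Step 4 above to each pair $z_{j-1}\prec z_j$. The levels $c$ increase with $j$, so by \eqref{e:gap} the curves are ordered near $\tau$. By Theorem \ref{t:main}(iii)(c), $z_j$ is the only possible cluster value between $y_j$ and $y_{j+1}$. It is attained there, since by \eqref{e:gap} the points near $P$ at which $u$ is close to $z_j$ satisfy $y_j(t)\le x<y_{j+1}(t)$, and $u(t,\cdot)$ is right continuous.

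(2) It is enough to show that, at each jump point $P\notin\Theta$, the set $\Cl(P)$ has two consecutive elements; the required curves are then those of $\T_1$. Suppose that it does not. Then the field is not linearly degenerate, and the compact set $\ell\cdot\Cl(P)$ is an interval. By \eqref{e:inj}, $\Cl(P)$ is a Lipschitz arc $c\mapsto z(c)$ with $\ell\cdot z(c)=c$. Since $g$ is constant on it, $(Df(z)-\sigma)z'=0$ a.e. It is thus an arc of an $i$-rarefaction curve on which $\lambda_i\equiv\sigma$, contrary to the hypothesis.
\end{proof}

\section{A counterexample for general strictly hyperbolic systems}\label{s:example}

As in \cite{BY1}, we use a triangular system. We arrange that the size of the jump along a line is a semicontinuous function which cannot be split into countably many continuous pieces. Such functions were found by Novikov and Adian \cite{NA}. The one below is a variant of Pawlikowski's function \cite{CMPS}, and we prove the property that we need.

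Let $X=(\N\cup\{\infty\})^{\N}$ be the product of countably many copies of the one-point compactification of $\N$. It is compact, metrizable and zero-dimensional, so it embeds in any interval. The function
\[
b(p):=\sum_{k\ge1}2^{-k}\,\one_{\{p_k=\infty\}}\in[0,1]
\]
is upper semicontinuous on $X$.

\begin{lemma}\label{l:diag}
For any closed sets $F_1,F_2,\ldots\subset X$ there is $p\in X$ such that, for each $n$, either $p\notin F_n$ or $b|_{F_n}$ is discontinuous at $p$.
\end{lemma}

\begin{proof}
We fix the coordinates of $p$ in stages. Let $Y$ be the set of points having the finitely many initial coordinates fixed before stage $n$. If $Y\not\subset F_n$, use the fact that $F_n$ is closed to fix finitely many further coordinates so that $p\notin F_n$. If $Y\subset F_n$, set the next coordinate $p_k$ equal to $\infty$. In this second case, whatever the later choices, replacing $p_k$ by $j\in\N$ gives points of $F_n$ which converge to $p$ as $j\to\infty$. At all of them $b$ equals $b(p)-2^{-k}$.
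\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
\textbf{Step 1.} Let $I_m=[2^{-m-1},2^{-m}]$, $m\ge1$, and place a copy $X_m$ of $X$ in the interior of $I_m$. On $X_m$ put $b_m=2^{-m}(1+b)$. The set
\[
\Big\{(v,\gamma)\in\R^2:v\notin\bigcup_m\operatorname{int}I_m\Big\}\cup\bigcup_m\big\{(v,\gamma):v\in X_m,\ \gamma\le b_m(v)\big\}
\]
is closed, so it is the zero set of a smooth function $\varphi\ge0$. Note that $\varphi_v=0$ wherever $\varphi=0$. Define $U(q,v)$ by
\[
U(0,v)=0,\qquad U_q(q,v)=1+\int_0^q\varphi_v(v,\gamma)\,d\gamma .
\]
Near the origin, the relation $u=U(q,v)$ can be solved smoothly as $q=F(u,v)$. The system
\begin{equation}\label{e:ex}
u_t+F(u,v)_x=0,\qquad v_t=0
\end{equation}
has eigenvalues $0$ and $1/U_q$. It is therefore strictly hyperbolic near the origin.

\textbf{Step 2.} Fix $m$ large and put $q_m=3\cdot2^{-m}$. Let $v(x)$ be the point of $I_m$ nearest to $x$. For $0\le\gamma\le q_m$ define
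\[
T(x,\gamma):=x+\int_0^\gamma\varphi(v(x),\gamma')\,d\gamma' .
\]
Since $\varphi_v$ vanishes when $v$ is an endpoint of $I_m$, we have $T_x=U_q(\gamma,v(x))>0$ for all $x$. Also $T_\gamma\ge0$. Put
\begin{align*}
q(t,x)&:=\int_0^{q_m}\one_{\{T(x,\gamma)<t\}}\,d\gamma,\\
u(t,x)&:=U(q(t,x),v(x))=\int_0^{q_m}T_x(x,\gamma)\,\one_{\{T(x,\gamma)<t\}}\,d\gamma .
\end{align*}
For each $\gamma$,
\[
\partial_t\big(T_x\one_{\{T<t\}}\big)+\partial_x\one_{\{T<t\}}=0
\]
in the sense of distributions. Hence $(u,v)$ is a weak solution of \eqref{e:ex}. Both $q(t,\cdot)$ and $v$ are monotone, so the values and the total variation of the solution are $O(2^{-m})$.

The solution is admissible. Indeed, replacing $T$ by $T+\delta\gamma$ does not change $T_x$, and it produces Lipschitz solutions of \eqref{e:ex} with the same bounds. Having no shocks, these are semigroup trajectories (\cite[Section 15]{BB}, \cite{BD}). They converge to $(u,v)$ in $L^1$ at each time as $\delta\to0$, and \eqref{e:lip} applies.

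\textbf{Step 3.} For $p\in X_m$, we have $T(p,\gamma)=p$ when $0\le\gamma\le b_m(p)$, and $T(p,\gamma)>p$ for larger $\gamma$. Thus $(t,x)=(p,p)$ is a jump point, with
\[
q(p,p-)=b_m(p),\qquad q(p,p+)=0 .
\]
Let $\Theta$ and $\T$ be given. After subdividing the curves, we may assume that each is defined on a compact interval. For $y\in\T$, the set $F_y=\{p\in X_m:y(p)=p\}$ is closed.

Suppose that $p\in F_y$ and that the first limit in \eqref{e:sides} holds at $(p,p)$ with $y^-=y$. For every $p'\in F_y$, the number $b_m(p')=q(p',y(p')-)$ is a limit of values of $q=F(u,v)$ taken to the left of the curve. It follows that $b|_{F_y}$ is continuous at $p$.

Apply Lemma \ref{l:diag} to the sets $F_y$, $y\in\T$, together with the singletons $\{p'\}$ such that $(p',p')\in\Theta$. The resulting point $p$ lies in none of these singletons, because a function on a singleton is continuous. It is also not a continuity point of any $b|_{F_y}$. So $P=(p,p)$ has the required property.
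\end{proof}

\end{document}
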